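\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Int}{\operatorname{int}}

\title[Affine lines and Weierstrass approximation]{Affine lines, polynomial loops and the Weierstrass approximation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V\subset\CC^N$ be an affine variety defined over $\R$. We study approximation, with interpolation, of paths and loops in $V(\R)$ by polynomials and trigonometric polynomials that take their values in $V(\R)$. (1) We prove that all paths in a component of the regular real locus can be approximated if and only if the pairs of points joined by polynomial paths form a set of positive measure. (2) If $V$ is smooth and $\A^1$-connected over $\CC$, we prove that every real loop which is contractible in $V$ can be approximated. (3) We solve both problems for smooth complete intersections of dimension at least two that are transverse to the hyperplane at infinity. No group action or unirationality is assumed.
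\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}
By the theorems of Weierstrass, a path in $\R^N$ is a limit of polynomial paths, and a loop is a limit of trigonometric polynomial loops. Finitely many values can be prescribed as well. This article asks when these statements remain true if the paths, the loops and their approximations must satisfy given polynomial equations.

\subsubsection{The approximation problem}
A \emph{real affine variety} is an irreducible closed algebraic set $V\subset\CC^N$ of dimension $n\geq1$ that is stable under complex conjugation. We write $V(\R)=V\cap\R^N$. The regular real locus $V_\reg(\R)$ is a real-analytic manifold of dimension $n$. Let $M$ be one of its connected components.

A \emph{polynomial path} in $M$ is an element $p\in\R[t]^N$ with $p([0,1])\subset M$. A \emph{trigonometric loop} in $M$ is a map $S^1\to M$ whose coordinates are trigonometric polynomials. We regard $S^1$ as the unit circle in $\CC$.

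\begin{definition}\label{def-approx}
A smooth path (respectively, loop) $\gamma$ in $M$ is \emph{approximable} if the following holds. For every $r\geq0$ and every finite subset $T$ of its domain, $\gamma$ is a $C^r$-limit of polynomial paths (respectively, trigonometric loops) in $M$ that have the same $r$-jet as $\gamma$ at each point of $T$.
\end{definition}

The answer depends on $V$. The trigonometric loops in a round circle are the maps $t\mapsto ct^k$, so they are far from dense. On the other hand, they are dense in the loop space of $SU(2)$.

\subsubsection{Earlier results}
Pressley and Segal proved that trigonometric loops are dense for every compact semisimple group \cite[Proposition 3.5.3]{PS}. Interpolation and rates of approximation in loop groups were studied in \cite{Lawton} and \cite{OS}. For complex targets, Forstneri\v c proved an algebraic Runge theorem for algebraically subelliptic manifolds \cite{For06}. These arguments use group actions or algebraic sprays, and the targets are unirational.

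If denominators without real zeros are allowed, one obtains the problem of approximation by regular maps. Bochnak and Kucharz solved it for curves mapping to rational varieties \cite{BK}. Benoist and Wittenberg combined approximation and interpolation in the tight approximation property \cite{BW}. They treated cubic hypersurfaces, intersections of two quadrics and homogeneous spaces, and raised the question for all rationally connected varieties.

Here no denominators are allowed, so the approximating curve may meet the divisor at infinity only at prescribed points. The appropriate substitute for rational connectedness is $\A^1$-connectedness, studied in \cite{KM} and \cite{CZ19}. The variety $V$ is \emph{$\A^1$-connected} if two general points lie on the image of a polynomial map $\CC\to V$. This condition concerns only the complex variety. For recent progress on the existence of such curves, see \cite{CT}.

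\subsubsection{Ingredients of the proof}
We use three ingredients.
\begin{itemize}
\item A family of polynomial curves $p\colon\CC\to V$ in which $p$ is locally determined by $p(0)$ and $p(1)$.
\item A scalar polynomial or Laurent polynomial $u$, given by Runge's theorem. It is close to $1$ where we wish to approximate, and close to $0$ elsewhere, except in a thin band. In the band we substitute $u$ into the curves of the family.
\item A monodromy argument. The band is a neighbourhood of a graph, so the only obstruction to choosing the curves along it is topological.
\end{itemize}
Grafting auxiliary solutions in order to prove a nonlinear Runge theorem is an idea of Donaldson \cite{Don}, which Gournay applied to holomorphic spheres \cite{Gou}. Our correction step is a simple form of the gluing of sprays \cite{Gro}, \cite{For17}. The substitution of $u$ makes the estimates independent of the degree and keeps the poles at the prescribed points.

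\subsection{Polynomial paths}
Our first result applies to every real affine variety, singular or not.

\begin{theorem}\label{thm-paths}
Let $V$ be a real affine variety and let $M$ be a connected component of $V_\reg(\R)$. The following are equivalent.
\begin{enumerate}
\item Every smooth path $[0,1]\to M$ is approximable.
\item Any two points of $M$ are the endpoints of a polynomial path in $M$.
\item The pairs of endpoints of polynomial paths in $M$ form a subset of $M\times M$ of positive measure.
\end{enumerate}
\end{theorem}

\begin{remark}
In particular, (3) implies that every finite subset of $M$ lies on a polynomial path. An interpolation theorem of a similar kind for complete rational curves on smooth open varieties is proved in \cite{Open}.
\end{remark}

\subsection{Trigonometric loops}
If $V(\R)$ is compact, then every polynomial path is constant. For loops, it turns out to be enough to have complex polynomial curves.

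\begin{theorem}\label{thm-loops}
Let $V$ be a smooth real affine variety which is $\A^1$-connected. Every smooth loop in $V(\R)$ that is contractible in the complex manifold $V$ is approximable. In particular, if $V$ is simply connected, then trigonometric loops are dense in $C^\infty(S^1,V(\R))$.
\end{theorem}

The loop does not need to be contractible in $V(\R)$. In the other direction, approximability of contractible loops forces all logarithmic tensors on $V$ to vanish (Proposition \ref{prop-converse}). For surfaces, this shows that $\A^1$-connectedness is also necessary (Corollary \ref{cor-surfaces}). Two questions about loops that we do not settle are stated in Section \ref{sec-general}.

\subsection{Complete intersections}
Let $F_1,\ldots,F_c\in\R[x_1,\ldots,x_N]$ have degrees $d_1,\ldots,d_c\geq1$, and let $F_i^\infty$ be the homogeneous part of $F_i$ of degree $d_i$. We call $V=\{F_1=\cdots=F_c=0\}$ a \emph{transverse complete intersection} if the $dF_i$ are independent at every point of $V$, and the $dF_i^\infty$ are independent at every nonzero common zero of the $F_i^\infty$ in $\CC^N$.

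\begin{theorem}\label{thm-ci}
Let $V\subset\CC^N$ be a transverse complete intersection of dimension at least two, and let $M$ be a connected component of $V(\R)$.
\begin{enumerate}
\item Every smooth loop in $M$ is approximable if and only if $\sum_i d_i<N$.
\item Every smooth path in $M$ is approximable if and only if $\sum_i d_i<N$ and $M$ is unbounded.
\end{enumerate}
\end{theorem}

For example, if $N>2k$, then every smooth $2\pi$-periodic real solution of
\[
x_1^{2k}+\cdots+x_N^{2k}=1
\]
is a limit of solutions in trigonometric polynomials.

\begin{remark}
Theorem \ref{thm-ci} covers general hypersurfaces of degree $N-1$. For large $N$ these are not known to be unirational, so the approximation theorems recalled above do not apply to them.
\end{remark}

\section{Preliminaries}

\subsection{Real structures}
We use two pairs $(\sigma,S)$, each consisting of an antiholomorphic involution of $\PP^1$ and a set of allowed poles:
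\begin{equation}\label{eq-pairs}
\sigma(t)=\bar t,\quad S=\{\infty\};\qquad\text{or}\qquad\sigma(t)=1/\bar t,\quad S=\{0,\infty\}.
\end{equation}
For a vector-valued map $f$ on a $\sigma$-invariant set, put $f^*(t)=\overline{f(\sigma(t))}$. We call $f$ \emph{real} if $f=f^*$, and we call $(f+f^*)/2$ its \emph{symmetrization}. The real rational functions with poles in $S$ are the real polynomials in the first case. In the second case they restrict on $S^1$ to the real trigonometric polynomials.

\subsection{Two-point families}
Let $P_d$ be the algebraic set of maps $p\in\CC[z]^N$ of degree at most $d$ with $p(\CC)\subset V$. Conjugation acts on the coefficients. Put
\[
e\colon P_d\to V\times V,\qquad e(p)=(p(0),p(1)).
\]
Thus $V$ is $\A^1$-connected exactly when $e$ is dominant for some $d$.

\begin{definition}
A \emph{two-point family} is a locally closed algebraic subset $W\subset P_d$, stable under conjugation, such that $e\colon W\to O$ is a finite \'etale cover of a dense Zariski open set $O\subset V_\reg\times V_\reg$.
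\end{definition}

\begin{lemma}\label{lem-family}
If $V$ is $\A^1$-connected, then it has a two-point family. If condition (3) of Theorem \ref{thm-paths} holds, then $V$ has a two-point family with a real point lying over $M\times M$.
\end{lemma}

\begin{proof}
Suppose that $Z\subset P_d$ is a closed algebraic subset of dimension $2n$ that is stable under conjugation and dominates $V\times V$. Then $Z$ is finite and \'etale over a dense open set $O\subset V_\reg\times V_\reg$. After replacing $O$ by its intersection with its conjugate, $Z\cap e^{-1}(O)$ is a two-point family.

For the first statement, take the closure of a closed point of the generic fibre of $e$, and let $Z$ be its union with its conjugate.

For the second, one of the countably many semialgebraic sets
\[
\Sigma_d=e(P_d(\R))\cap(M\times M)
\]
has positive measure, and hence has dimension $2n$. Choose a semialgebraic section $\Sigma_d\to P_d(\R)$ of $e$, not necessarily continuous. Its image has dimension $2n$, and so does its Zariski closure $Z$ (see \cite[Section 2.8]{BCR}). The set $\Sigma_d$ is Zariski dense in $V\times V$. Therefore $Z$ dominates $V\times V$, and the section gives a real point over $O\cap\Sigma_d$.
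\end{proof}

Given a two-point family and a real point $x_0$ in the first projection of $O$, we put
\begin{equation}\label{eq-cover}
V^\circ=\{y\in V:(x_0,y)\in O\},\qquad W^\circ=\{p\in W:p(0)=x_0\}.
\end{equation}
Then $V^\circ$ is a dense Zariski open subset of $V$. The map $p\mapsto p(1)$ is a finite covering $W^\circ\to V^\circ$ that commutes with conjugation.

\subsection{A retraction}\label{sec-retraction}
Let $g$ be the sum of the squares of real generators of the ideal of the singular locus of $V$, with $g=1$ if $V$ is smooth. Then $U=V\cap\{g\neq0\}$ is a smooth affine variety over $\R$, and $U(\R)=V_\reg(\R)$.

Since $U$ is affine, $TU$ has a complement $\mathcal N$ in the trivial bundle $U\times\CC^N$, defined over $\R$. Let $\Pi_y\colon\CC^N\to\mathcal N_y$ be the projection along $T_yU$. The map $(y,\nu)\mapsto y+\nu$ is biholomorphic from a neighbourhood of the zero section of $\mathcal N$ onto a neighbourhood of $U$ in $\CC^N$. This gives a holomorphic retraction $\rho(y+\nu)=y$ that commutes with conjugation. Define
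\[
\theta(a,y)=y+\Pi_y(a-\rho(a)).
\]
On a neighbourhood of $\{(y,y):y\in U\}$ in $\CC^N\times U$, we have
\begin{equation}\label{eq-theta}
\rho(\theta(a,y))=y,\qquad\theta(a,\rho(a))=a.
\end{equation}

\subsection{Holomorphic approximation}

\begin{lemma}\label{lem-mergelyan}
Let $K\subsetneq\PP^1$ be a $\sigma$-invariant compact set whose complement has finitely many components. Let $f\colon K\to U$ be real, continuous, and holomorphic on $\Int K$. Let $T\subset\Int K$ be a finite set of fixed points of $\sigma$, and let $r\geq0$. Then $f$ is a uniform limit of real holomorphic maps from neighbourhoods of $K$ to $U$ that have the same $r$-jets as $f$ on $T$.
\end{lemma}

\begin{proof}
Choose an affine coordinate in which $K$ is bounded. By Mergelyan's theorem for compact sets with finitely many complementary components \cite[Chapter II]{Gam}, $f$ is a uniform limit of rational maps to $\CC^N$ with poles off $K$. Their jets on $T$ converge to those of $f$. We can therefore correct these jets by adding Hermite interpolation polynomials that tend to zero. Now symmetrize and compose with $\rho$.
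\end{proof}

\begin{remark}\label{rmk-analytic}
In the same way, a smooth loop in $U(\R)$ is a $C^r$-limit of real-analytic loops in $U(\R)$ with the same $r$-jets on a given finite set. One approximates and interpolates by trigonometric polynomials in $\R^N$, and then applies $\rho$.
\end{remark}

\section{A Runge theorem with prescribed poles}\label{sec-runge}

\subsection{An example}
Suppose that $V=\CC^N$ and that $f$ is holomorphic near a compact set $K$. Let $B$ be a thin band around $\partial K$. Suppose that $u$ is a rational function which is close to $1$ on the inner edge of $B$ and close to $0$ on the outer edge. On $B$, consider
\[
(1-u(t))\,x_0+u(t)\,f(t).
\]
This map nearly agrees with $f$ on one edge and with the constant $x_0$ on the other. Small holomorphic changes of $f$ and $x_0$ make the three pieces fit exactly, and the result is a rational map. The function $u$ may be very large in the middle of $B$, but those values play no part in the correction.

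For general $V$, we replace the straight line from $x_0$ to $f(t)$ by a member of a two-point family.

\subsection{The statement}
Fix one of the pairs $(\sigma,S)$ in \eqref{eq-pairs}. Fix also a two-point family $W$ and a real point $x_0$ as in \eqref{eq-cover}.

\begin{theorem}\label{thm-runge}
Let $K,f,T,r$ be as in Lemma \ref{lem-mergelyan}, with $\Int K\neq\emptyset$. Put $G=\partial K$ and assume that
\begin{enumerate}
\item[(a)] $S\subset G$, and every connected component of $G$ meets $S$;
\item[(b)] $f(G)\subset V^\circ$, and $f|_G$ has a real continuous lift to $W^\circ$.
\end{enumerate}
Then, uniformly on compact subsets of $\Int K$, the map $f$ is a limit of real rational maps $h\colon\PP^1\setminus S\to V$ that have the same $r$-jets as $f$ on $T$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm-runge}}
If a real map $f'\colon K\to U$ is uniformly close to $f$, then the homotopy $\rho((1-s)f+sf')$, $0\leq s\leq1$, sends $G$ into $V^\circ$. Its lift to $W^\circ$ is real by uniqueness of lifts, so $f'$ also satisfies (b). By Lemma \ref{lem-mergelyan}, we may thus assume that $f$ is holomorphic near $K$.

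We write
\[
f_0\equiv x_0,\quad f_1=f,\qquad\Omega_0=\PP^1\setminus K,\quad\Omega_1=\Int K.
\]
Let $\ell(t)$ be the spherical distance from $t$ to $G$. It is $\sigma$-invariant.

\subsubsection{The curves along $G$}
For $t$ near $G$ and $\xi=(\xi_0,\xi_1)$ near $0$ in $\CC^N\times\CC^N$, consider the holomorphic map
\[
(t,\xi)\longmapsto\bigl(\rho(f_0(t)+\xi_0),\ \rho(f_1(t)+\xi_1)\bigr)\in O.
\]
By (b), it lifts to $W$ over the compact set $G\times\{0\}$. A lift to a covering space over a compact set extends to a neighbourhood, and the germ of the extension is unique. Hence we obtain a holomorphic lift near $G\times\{0\}$ that is compatible with conjugation.

We denote the corresponding polynomial curve by $z\mapsto\Phi(t,\xi,z)\in V$. Its coefficients are holomorphic in $(t,\xi)$, and
\[
\Phi(t,\xi,j)=\rho(f_j(t)+\xi_j),\qquad j=0,1.
\]
Near $G\times\{0\}\times\{j\}$, define
\[
R_j(t,\xi,z)=\theta\bigl(f_j(t)+\xi_j,\ \Phi(t,\xi,z)\bigr)-f_j(t)-\xi_j.
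\]
The identities \eqref{eq-theta} give
\begin{equation}\label{eq-R}
\Phi(t,\xi,z)=\rho\bigl(f_j(t)+\xi_j+R_j(t,\xi,z)\bigr),\qquad R_j(t,\xi,j)=0.
\end{equation}
By compactness, there is $\delta>0$ such that $R_j$ is holomorphic and bounded, and satisfies \eqref{eq-R}, wherever $\ell(t)$, $|\xi|$ and $|z-j|$ are less than $2\delta$. Cauchy's estimates give a constant $C$ with
\begin{equation}\label{eq-estimate}
|R_j|+|\partial_\xi R_j|\leq C|z-j|\qquad\text{if }\ \ell(t),\ |\xi|,\ |z-j|\leq\delta.
\end{equation}

\subsubsection{The linear gluing problem}
Fix a compact set $Q\subset\Omega_1$ containing $T$, on which we will approximate $f$. Choose $0<\epsilon<\delta/3$ so small that $\ell>3\epsilon$ on $Q$, and that each $\Omega_j$ contains a point where $\ell>3\epsilon$. Put
\[
B=\{\ell<3\epsilon\},\qquad A_j=\Omega_j\cap\{\ell>\epsilon\}.
\]
These three open sets are $\sigma$-invariant and cover $\PP^1$, and $A_0\cap A_1=\emptyset$. For a $\sigma$-invariant open set $Y$, let $H(Y)$ be the real Banach space of bounded real holomorphic maps $Y\to\CC^N$, with the supremum norm.

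\begin{lemma}\label{lem-cousin}
For $j=0,1$, there are bounded linear operators
\[
\mathsf A_j\colon H(A_j\cap B)\to H(A_j),\qquad\mathsf B_j\colon H(A_j\cap B)\to H(B)
\]
such that $\mathsf A_jR-\mathsf B_jR=R$ on $A_j\cap B$, and such that the $r$-jets of $\mathsf A_1R$ vanish on $T$.
\end{lemma}

\begin{proof}
Choose an affine coordinate whose pole is a point of $\Omega_{1-j}$ where $\ell>3\epsilon$. In this coordinate, $A_j\cup B$ is bounded. Let $\chi$ be a smooth function with compact support in $A_j$ that equals $1$ on $\Omega_j\cap\{\ell\geq2\epsilon\}$.

The form $R\,\bar\partial\chi$ has compact support in $A_j\cap B$. Its Cauchy--Green transform $v$ satisfies $\bar\partial v=R\,\bar\partial\chi$. It depends linearly on $R$, and it is bounded on $A_j\cup B$ by a fixed multiple of $\|R\|$. If $j=1$, then $v$ is holomorphic near $T$, and we subtract from it the Hermite polynomial of its $r$-jets on $T$. This preserves the properties just listed.

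The maps $v+(1-\chi)R$ on $A_j$ and $v-\chi R$ on $B$ are holomorphic, where the products are extended by zero. Their difference is $R$, and the first equals $v$ near $T$ when $j=1$. Let $\mathsf A_jR$ and $\mathsf B_jR$ be their symmetrizations.
\end{proof}

\subsubsection{The function $u$}
The compact set $\{\ell\geq\epsilon\}$ lies in $\Omega_0\sqcup\Omega_1$. Every point of its complement is joined to $G$ by a shortest arc, which stays in that complement. By (a), every component of the complement therefore contains a point of $S$.

Apply Runge's theorem to the function that equals $j$ on $\Omega_j$, and symmetrize. For each $\kappa\in(0,\delta)$, we get a real rational function $u$ with poles only in $S$ such that
\begin{equation}\label{eq-u}
|u-j|\leq\kappa\quad\text{on }A_j,\qquad j=0,1.
\end{equation}
The constant $C$ and the operators $\mathsf A_j,\mathsf B_j$ were chosen before $\kappa$ and $u$.

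\subsubsection{The nonlinear gluing problem}
For $\xi\in H(B)^2$ with $\|\xi\|\leq\delta$, define $\mathcal R_j(\xi)\in H(A_j\cap B)$ by
\[
\mathcal R_j(\xi)(t)=R_j(t,\xi(t),u(t)).
\]
By \eqref{eq-estimate} and \eqref{eq-u}, the map $\mathcal R_j$ is bounded by $C\kappa$ and has Lipschitz constant at most $C\kappa$. For small $\kappa$, the map
\[
\xi\longmapsto\bigl(\mathsf B_0\mathcal R_0(\xi),\ \mathsf B_1\mathcal R_1(\xi)\bigr)
\]
is therefore a contraction of the closed ball of radius $\delta$. Let $\xi$ be its fixed point, and put $\eta_j=\mathsf A_j\mathcal R_j(\xi)$. Then $\|\eta_j\|$ is at most a fixed multiple of $\kappa$, and
\begin{equation}\label{eq-match}
\eta_j=\xi_j+\mathcal R_j(\xi)\quad\text{on }A_j\cap B.
\end{equation}

For small $\kappa$ we can define
\[
h(t)=\begin{cases}
\rho(f_j(t)+\eta_j(t)),&t\in A_j,\quad j=0,1,\\
\Phi(t,\xi(t),u(t)),&t\in B\setminus S.
\end{cases}
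\]
The second line makes sense whatever the size of $u(t)$, since $\Phi$ is a polynomial in $z$. By \eqref{eq-R} and \eqref{eq-match}, the definitions agree on the overlaps. So $h\colon\PP^1\setminus S\to V$ is real and holomorphic.

Near $S$, the map $h$ is a polynomial in $u$ with holomorphic coefficients. Its coordinates are thus meromorphic on $\PP^1$, and hence rational. It has the same $r$-jets as $f$ on $T$, because those of $\eta_1$ vanish. Finally, $h\to f$ uniformly on $Q\subset A_1$ as $\kappa\to0$. This proves Theorem \ref{thm-runge}.\qed

\section{The Weierstrass theorem for paths}

\begin{proof}[Proof of Theorem \ref{thm-paths}]
Any two points of $M$ are joined by a smooth path, so (1) implies (2). Clearly (2) implies (3).

Assume (3). By Lemma \ref{lem-family}, there is a two-point family with a real point $w_0$ such that $e(w_0)=(x_0,y_0)\in M\times M$. We use this point $x_0$ in \eqref{eq-cover}, so that $y_0\in V^\circ$.

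Let $\gamma,T,r$ be as in Definition \ref{def-approx}. Extend $\gamma$ to a smooth map $\R\to M$ of period $3$ with $\gamma(-1)=y_0$. By Remark \ref{rmk-analytic}, we may assume that $\gamma$ is real-analytic. It then extends to a real periodic holomorphic map from a strip into $U$.

Since $\gamma(-1)\in V^\circ$, the preimage of $V\setminus V^\circ$ is a discrete periodic subset of the strip. For small $b>0$, it has no nonreal point with $|\operatorname{Im}t|\leq b$. Let $k$ be the factorial of the degree of $W^\circ\to V^\circ$, and put
\[
K'=\{t:-1\leq\operatorname{Re}t\leq3k-1,\ |\operatorname{Im}t|\leq b\},\qquad L=[3k-1,+\infty].
\]
The compact set $K=K'\cup L\subset\PP^1$ has connected complement. Its boundary $G=\partial K'\cup L$ is connected and contains $\infty$. Define $f=\gamma$ on $K'$ and $f=y_0$ on $L$. Then $f$ is continuous and real for $\sigma(t)=\bar t$, and $f(G)\subset V^\circ$.

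It remains to find the lift in Theorem \ref{thm-runge}(b). Let $\lambda\in\pi_1(V^\circ,y_0)$ be the image under $\gamma$ of the polygonal path with vertices
\[
-1,\quad-1+ib,\quad2+ib,\quad2.
\]
By periodicity, the upper half of $\partial K'$ maps to a loop of class $\lambda^k$. This class acts trivially on the fibre of $W^\circ$ over $y_0$. So the lift of the upper half that starts at $w_0$ also ends at $w_0$. As $w_0$ is real, we can extend this lift to the lower half by conjugation, and to $L$ by the constant $w_0$.

Theorem \ref{thm-runge} now gives real polynomial maps $h\colon\CC\to V$ with the required jets, converging to $\gamma$ uniformly on a complex neighbourhood of $[0,1]$. By Cauchy's estimates, they converge in $C^r$ on $[0,1]$. Since $M$ is open in $V(\R)$, they eventually send $[0,1]$ into $M$.
\end{proof}

\section{The Weierstrass theorem for loops}

In this section $\sigma(t)=1/\bar t$ and $V$ is smooth, so $U=V$. The boundary of $K$ will be disjoint from the unit circle, and we will not need real points of $W$. We can no longer remove the monodromy by repeating the loop. Instead, we attach holomorphic discs.

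\begin{proof}[Proof of Theorem \ref{thm-loops}]
Let $\gamma,T,r$ be given. Take a two-point family from Lemma \ref{lem-family}. Every nonempty open subset of $V(\R)$ is Zariski dense in $V$, so we can choose a real point $x_0$ as in \eqref{eq-cover}. For the same reason, after a small perturbation away from $T$, the loop $\gamma$ meets $V^\circ$.

By Remark \ref{rmk-analytic}, we may assume that $\gamma$ is real-analytic. For a suitable $a>1$, it extends holomorphically to a neighbourhood of
\[
A=\{a^{-1}\leq|t|\leq a\}
\]
and sends the circle $|t|=a$ into $V^\circ$. Let $\lambda\in\pi_1(V^\circ,\gamma(a))$ be the class of this circle, oriented anticlockwise.

\smallskip
\emph{Step 1: meridians.}
Let $\phi$ be a holomorphic map from a closed disc to $V$ that sends the boundary into $V^\circ$. Let $\alpha$ be a path in $V^\circ$ from $\gamma(a)$ to the image of a boundary point. We call the loop that follows $\alpha$, then the boundary of $\phi$ anticlockwise, then $\alpha^{-1}$, a \emph{meridian}.

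Since $V$ is smooth, the kernel of $\pi_1(V^\circ)\to\pi_1(V)$ is generated by meridians. Indeed, small discs transverse to the divisorial components of $V\setminus V^\circ$ suffice. By hypothesis, $\lambda$ lies in this kernel. The monodromy group of $W^\circ\to V^\circ$ is finite, so the inverse of each of its elements is a positive power of that element. Hence there are meridians $m_1,\ldots,m_k$, given by pairs $(\alpha_j,\phi_j)$, such that
\begin{equation}\label{eq-word}
m_1\cdots m_k\,\lambda
\end{equation}
has trivial monodromy.

\smallskip
\emph{Step 2: enlarging the annulus.}
Choose distinct points $t_1,\ldots,t_k$ on $|t|=a$, in anticlockwise order after $a$. At each $t_j$, attach a short outward radial segment $I_j$ ending on the boundary of a small closed disc $\Delta_j$. We take the sets $I_j\cup\Delta_j$ pairwise disjoint, and meeting $A$ only at $t_j$.

Extend $\gamma$ to $\Delta_j$ by $\phi_j$. On $I_j$, extend it by the path that returns from $\gamma(t_j)$ to $\gamma(a)$ along the image of the circle, clockwise, and then follows $\alpha_j$. Reflect this construction by $\sigma$. We obtain a real continuous map on a compact set $K_0$ with two complementary components. It is holomorphic on $\Int K_0$ and sends $\partial K_0$ into $V^\circ$. The walk around the outside of $K_0$ maps to the class \eqref{eq-word}.

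By Lemma \ref{lem-mergelyan}, we can approximate this map, keeping its jets on $T$, by a real map $f$ that is holomorphic near $K_0$. If the approximation is close enough, the two maps are homotopic in $V^\circ$ on $\partial K_0$.

Choose a Jordan curve $\Gamma$ surrounding $K_0$ that closely follows the walk around its outside. We take it so close that $f$ is holomorphic on the closed region $K'$ between $\sigma(\Gamma)$ and $\Gamma$, and that $f|_\Gamma$ is freely homotopic in $V^\circ$ to \eqref{eq-word}. Then $f|_\Gamma$ lifts to a loop in $W^\circ$.

\smallskip
\emph{Step 3: reaching the poles.}
Join $\Gamma$ to $\infty$ by a smooth simple arc $L$ that meets $K'$ only at its initial point. Put
\[
K=K'\cup L\cup\sigma(L),
\]
and extend $f|_{K'}$ by constants on the two arcs. The complement of $K$ has two components. Its boundary has the two components $\Gamma\cup L$ and $\sigma(\Gamma\cup L)$, which contain $\infty$ and $0$ respectively. The lift on $\Gamma$ extends by a constant to $L$, and by conjugation to the second component.

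Theorem \ref{thm-runge} gives real Laurent polynomial maps $\CC^*\to V$ with the required jets, converging to $f$ uniformly near $S^1$. The map $f$ can be taken arbitrarily close to $\gamma$ on $A$. Cauchy's estimates then give the $C^r$-approximation of $\gamma$.
\end{proof}

\section{A necessary condition}

Let $V$ be a smooth real affine variety. Write $V=X\setminus D$, where $X$ is a smooth complex projective variety and $D$ is a simple normal crossings divisor. The next argument is the usual one for very free curves.

\begin{proposition}\label{prop-converse}
Let $M$ be a connected component of $V(\R)$. Suppose that all smooth paths in $M$ are approximable, or that all smooth loops contractible in $M$ are approximable. Then
\begin{equation}\label{eq-vanishing}
H^0\bigl(X,\Omega_X^1(\log D)^{\otimes m}\bigr)=0\qquad\text{for all }m\geq1.
\end{equation}
\end{proposition}

\begin{proof}
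Every point of $M\times M$ has the form $(h(1),h(-1))$ for a trigonometric loop $h$. In the first case, compose a polynomial path with $(2-t-t^{-1})/4$. In the second, interpolate a loop that runs along a path and back.

A countable union of proper subvarieties of $V\times V$ cannot contain $M\times M$. Hence there are a smooth variety $Y$ and a morphism $F\colon Y\times\CC^*\to V$ such that $y\mapsto(F(y,1),F(y,-1))$ is a submersion. After shrinking $Y$, the map $F$ extends to a morphism $Y\times\PP^1\to X$.

The preimage of $D$ is contained in $Y\times\{0,\infty\}$. So the tangent vectors to $Y$ at $y$ give sections of
\[
E_y=F(y,\cdot)^*T_X(-\log D).
\]
These sections take arbitrary values at the two points $\pm1$. Every line bundle summand of $E_y$ therefore has positive degree, and $(E_y^\vee)^{\otimes m}$ has no nonzero section. Thus every section in \eqref{eq-vanishing} vanishes on the image of $F$, which is Zariski dense.
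\end{proof}

\begin{corollary}\label{cor-surfaces}
Let $V$ be a smooth real affine surface with $V(\R)\neq\emptyset$. All smooth loops that are contractible in $V(\R)$ are approximable if and only if $V$ is $\A^1$-connected.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{thm-loops}. For the other, we use the theorem of Zhu \cite{Zhu}: if a log smooth surface $(X,D)$ satisfies \eqref{eq-vanishing}, then two general points lie on a rational curve whose normalization has at most one point over $D$. By Proposition \ref{prop-converse}, this applies, so $V$ is $\A^1$-connected.
\end{proof}

\section{Complete intersections via degeneration}

Let $V$ be a transverse complete intersection of dimension $n\geq2$. Its closure $X\subset\PP^N$ is a smooth complete intersection, and $D=X\setminus V\subset\PP^{N-1}$ is a smooth hyperplane section.

\subsection{Degeneration to the cone}
Put
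\[
F_{i,s}(x)=s^{d_i}F_i(x/s),\qquad V_s=\{F_{1,s}=\cdots=F_{c,s}=0\}.
\]
Then $V_s=sV$ for $s\neq0$, and $V_0$ is the affine cone over $D$. The family is smooth along $V_0\setminus\{0\}$.

For small $s$, the variety $V_s$ is transverse to the unit sphere. By rescaling, it is transverse to all larger spheres. So for small $s\neq0$ it retracts onto its intersection with the unit ball, which is the Milnor fibre of the isolated complete intersection singularity $V_0$. By Hamm's theorem \cite{Hamm}, this fibre is homotopy equivalent to a bouquet of $n$-spheres. Hence $V$ is simply connected.

\subsection{Polynomial curves}
We now obtain polynomial curves from rational curves in the boundary, following an idea of Chen and Zhu \cite{CZ14}, \cite{CZ19}. We give the argument because we need it over $\R$.

\begin{lemma}\label{lem-ci}
Suppose that $\sum_i d_i<N$. Then $V$ is $\A^1$-connected, and every unbounded component of $V(\R)$ satisfies condition (3) of Theorem \ref{thm-paths}.
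\end{lemma}

\begin{proof}
The variety $D$ is Fano of positive dimension. By \cite{Cam} and \cite{KMM}, it is rationally connected, so there is a morphism $\PP^1\to D$ along which $T_D$ is ample. Represent it by a vector $q$ of binary forms of degree $d$ without common zero. The Jacobian matrix of the $F_i^\infty$ defines a vector bundle $E$ on $\PP^1$ by the exact sequence
\[
0\to E\to\OO(d)^{\oplus N}\to\bigoplus_i\OO(dd_i)\to0.
\]
The Euler sequence becomes
\[
0\to\OO\xrightarrow{\ q\ }E\to q^*T_D\to0.
\]
The two partial derivatives of $q$ define a map $\OO(1)^{\oplus2}\to E$, and $q$ factors through it by Euler's identity. A map $E\to\OO(k)$ with $k\leq0$ must therefore kill $q$. It then factors through the ample bundle $q^*T_D$, so it is zero. This shows that $E$ is ample.

Regard $q$ as a polynomial map $\CC\to V_0\setminus\{0\}$. Consider the equations $F_{i,s}(p)=0$ for $p\in\CC[z]^N$ of degree at most $d$. At $(s,p)=(0,q)$, their differential with respect to $p$ is surjective because $H^1(E)=0$. Its kernel is $H^0(E)$. As $H^1(E(-2))=0$, this kernel surjects onto
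\[
T_{q(0)}V_0\oplus T_{q(1)}V_0.
\]
By the implicit function theorem, for small $s$ there are solutions $p_s\to q$ at which the space of solutions is smooth and evaluation at $0$ and $1$ is a submersion to $V_s\times V_s$. Dividing by $s\neq0$, we see that $V$ is $\A^1$-connected.

Now let $M$ be an unbounded component of $V(\R)$. Choose $x_k\in M$ with $|x_k|\to\infty$ and $x_k/|x_k|\to a$. Then $a$ is a nonzero real point of $V_0$. Koll\'ar proved that every real point of a smooth projective real variety which is rationally connected over $\CC$ is the image of $0$ under a real morphism from $\PP^1$ along which the tangent bundle is ample \cite{Kol}. We may thus take $q$ real with $q(0)=a$, and $p_s$ real for real $s$.

The family $(V_s)$ is smooth at $(0,a)$. So, in a suitable neighbourhood of this point, its real points $(s,x)$ with $s>0$ form a connected set. The map $(s,x)\mapsto x/s$ sends this set into one component of $V(\R)$. That component is $M$, since the set contains $(1/|x_k|,x_k/|x_k|)$ for large $k$.

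For small $s>0$, the real polynomial $p_s/s$ therefore sends $0$, and hence all of $\R$, into $M$. The same holds for the nearby real solutions. Since evaluation is a submersion, their endpoints fill a nonempty open subset of $M\times M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ci}]
Suppose that $\sum_i d_i<N$. Since $V$ is simply connected, Lemma \ref{lem-ci} and Theorem \ref{thm-loops} show that every loop in $M$ is approximable. If $M$ is unbounded, Lemma \ref{lem-ci} and Theorem \ref{thm-paths} show the same for paths.

A polynomial path in $M$ sends all of $\R$ into $M$. If $M$ is bounded, it is therefore constant, and nonconstant paths are not approximable.

Finally, suppose that $\sum_i d_i\geq N$. By adjunction,
\[
\Omega_X^n(\log D)=\OO_X\Bigl(\sum_i d_i-N\Bigr)
\]
has a nonzero section. It is a subsheaf of $\Omega_X^1(\log D)^{\otimes n}$. By Proposition \ref{prop-converse}, some path and some loop in $M$ are not approximable.
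\end{proof}

\section{Further cases}\label{sec-general}

Theorem \ref{thm-paths} is a necessary and sufficient condition for every real affine variety. For loops, our results leave two questions open.

The first concerns loops that are not contractible in $V$. A smooth $\A^1$-connected variety has finite fundamental group. Indeed, the map $W^\circ\to V$ is homotopic to a constant through the maps $p\mapsto p(s)$, $0\leq s\leq1$. So the surjection $\pi_1(V^\circ)\to\pi_1(V)$ kills a subgroup of finite index. Theorem \ref{thm-loops} therefore applies to a fixed iterate of every real loop. When $\pi_1(V)\neq1$, we do not prove that every loop is itself approximable.

The second is whether $\A^1$-connectedness is always necessary for the approximation of contractible loops. We have proved this for surfaces and for transverse complete intersections. In general we obtain only the vanishing \eqref{eq-vanishing}.

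\begin{remark}
All our necessary conditions use the interpolation in Definition \ref{def-approx}. They do not exclude that, on some variety which is not $\A^1$-connected, a countable union of small families of curves is dense in the space of paths or loops.
\end{remark}

\end{document}
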